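\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\DeclareMathOperator{\dv}{div}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Nearly linear edge-connectivity decomposes a graph\\ into any given tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a tree $T$ with $m$ edges, let $k(T)$ be the least $k$ such that every $k$-edge-connected
simple graph whose number of edges is divisible by $m$ decomposes into copies of $T$.
Bar\'at and Thomassen conjectured that $k(T)$ is finite. This is now a theorem, but the best
known general bound is exponential in $m$. We prove that $k(T)\le m(\log m)^{O(1)}$, which is
optimal for every tree up to the logarithmic factor. It follows that if $F$ is a family of trees
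with $h$ edges altogether, then edge-connectivity $h(\log h)^{O(1)}$ makes a graph totally
$F$-decomposable, whatever its order and degrees.
\end{abstract}

\section{Introduction}
Graphs are finite and simple unless we call them multigraphs, and logarithms are to base $2$.
A {\em $T$-decomposition} of $G$ is a partition of $E(G)$ into copies of $T$.
Let $F=\{H_1,\ldots,H_q\}$ be a family of trees, each with at least one edge. Following Yuster
\cite{Yu2}, we call $G$ {\em totally $F$-decomposable} if, whenever nonnegative integers
$\alpha_i$ satisfy $\sum\alpha_ie(H_i)=e(G)$, the edges of $G$ can be partitioned into $\alpha_i$
copies of $H_i$ for $i=1,\ldots,q$.

Yuster \cite{Yu1} proved that an $n$-vertex graph of size divisible by $m$ decomposes into any
$m$-edge tree if its edge expansion is at least $10m^4\sqrt{n\log n}$. In \cite{Yu2} he showed
that logarithmic expansion is enough when all degrees are logarithmic. He deduced that $G(n,p)$
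is almost surely totally $F$-decomposable for $np\ge(28h)^{30}\log n$, where $F$ is fixed and
$h=\sum e(H_i)$.

Bar\'at and Thomassen \cite{BT} conjectured that edge-connectivity alone is enough. That is,
there is a least integer $k(T)$ such that every $k(T)$-edge-connected graph of size divisible by
$m=e(T)$ has a $T$-decomposition. For stars this is Thomassen's solution of the weak circular
flow conjecture \cite{Th1}, and there $k(T)=O(m)$ \cite{LTWZ}. The full conjecture was proved by
Bensmail, Harutyunyan, Le, Merker and Thomass\'e \cite{BHLMT}, building on Merker \cite{Me},
with a bound of factorial type. The best general result known to us is due to Hasanvand
\cite{Ha}: edge-connectivity $O(m)$ suffices if the minimum degree is at least $2^{cm}$ for a
suitable constant $c$, or if the girth exceeds the diameter of $T$. In particular
$k(T)\le2^{O(m)}$. For paths, large minimum degree reduces the required edge-connectivity to $3$
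\cite{KT}.

In the other direction, $k(T)\ge m-1$ for every tree with $m\ge3$ edges. Indeed, $K_m$ for odd
$m$, and $K_m$ minus a perfect matching for even $m$, have size divisible by $m$ and too few
vertices to contain $T$. Our main result is that this bound is close to the truth.

\begin{theo}\label{main}
There is an absolute constant $C$ such that, for every tree $T$ with $m\ge1$ edges, every
$Cm(\log 2m)^{300}$-edge-connected graph of size divisible by $m$ has a $T$-decomposition.
\end{theo}

Thus $k(T)=m^{1+o(1)}$, uniformly over all trees. The theorem extends to families.

\begin{coro}\label{family}
There is an absolute constant $C'$ such that, for every family $F$ of trees with $h$ edges
altogether, every $C'h(\log 2h)^{300}$-edge-connected graph is totally $F$-decomposable.
\end{coro}

For $np\ge2\log n$ the edge-connectivity of $G(n,p)$ is almost surely $\Omega(np)$ \cite{Bo}.
So the family in Yuster's theorem may be almost as large as the average degree.

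\begin{coro}
If $np\ge2\log n$, then almost surely $G(n,p)$ is totally $F$-decomposable for all families $F$
of trees with at most $np/(\log np)^{301}$ edges altogether.
\end{coro}

The proofs in \cite{Yu1,Yu2,BHLMT,Ha} first decompose the whole graph into homomorphic images of
$T$ and then repair those that are not trees. The repair is the source of the exponential bound
in \cite{Ha}. We use absorption instead, a method applied to decompositions of dense graphs in
\cite{BKLO}. Our absorbers exist in every graph of average degree $m(\log m)^{O(1)}$. The rest of
the graph is covered by partial copies of $T$ that can be completed inside the absorbers.
Edge-connectivity is then used to leave a multiple of $m$ edges in each absorber. One of our
tools is the strong thin tree theorem, which appears in a recent preprint \cite{OA}; see also the
discussion in \cite{KOY}.

Section 2 derives Theorem \ref{main} and Corollary \ref{family} from two lemmas, which are proved
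in Appendix A. Section 3 lists some open problems.

\section{Proof of the main result}
Let $T$ be a tree with $m$ edges and put $\ell=\lceil\log m\rceil$. By \cite{BHLMT} we may assume
that $m$ exceeds any absolute constant. All implicit constants are absolute. Theorem \ref{main}
then reduces to the following statement.

\begin{lemma}\label{large}
Let $\lambda=m\ell^{300}$. Every $2\lambda$-edge-connected graph of size divisible by $m$ has a
$T$-decomposition.
\end{lemma}

An {\em absorber} is a nonempty graph $Q$ with a spanning subgraph $Q^0$ such that
$\delta(Q^0)\ge m\ell^{37}/2$, and $Q-F$ has a $T$-decomposition for every $F\subseteq E(Q^0)$
with $|F|\equiv e(Q)\pmod m$.

\begin{lemma}\label{absorber}
Every graph of minimum degree at least $2m\ell^{250}$ contains an absorber.
\end{lemma}

In a rooted tree, a {\em branch at $z$} consists of an edge from $z$ to a child $c$, called its
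{\em first edge}, together with the subtree below $c$, called its {\em stub}. The stub is rooted
at $c$. We write $|\beta|$ for the number of edges of a branch $\beta$.

Root $T$ at a leaf $r$. For every $i\ge0$ with $2^i\le m/2$, let $z_i$ be a deepest vertex with at
least $2^i$ edges below it. Then $z_i\ne r$, and each branch at $z_i$ has at most $2^i$ edges. So
there is a set $\cS_i$ of branches at $z_i$ whose union $S_i$ satisfies
$$2^{i-1}\le e(S_i)\le2^i .$$
We root $S_i$ at $z_i$, and likewise the tree $T-S_i$ formed by the other edges. Note that $S_0$
is a pendant edge. We regard the sets $\cS_i$ as disjoint and call their members {\em types}. The
sizes of all types add up to at most $m$. Let $\mu$ be the power of two with
$\ell^{33}\le\mu<2\ell^{33}$.

\begin{lemma}\label{balanced}
Let $D=\mu2^i\le2m$. Suppose that a nonempty bipartite graph with sides $A,B$ has at least
$D(|A|+|B|)/100$ edges, and that all degrees in $A$ are at most $D$. Then it contains a nonempty
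family of edge-disjoint copies of $S_i$, rooted in $A$, such that every $a\in A$ which is the root
of $x$ copies is incident with exactly $x\,e(S_i)$ edges of the family.
\end{lemma}

Lemmas \ref{absorber} and \ref{balanced} are proved in Appendix A. We freely use Hall's theorem,
the max-flow min-cut and integrality theorems, Chernoff's bound and the local lemma. We also use
the theorem of Nash-Williams and Tutte that a $2k$-edge-connected multigraph has $k$ edge-disjoint
spanning trees. For a flow $f$, let $\dv f(v)$ be its outflow minus its inflow at $v$. Two further
results are needed in this section.

\begin{theo}[strong thin trees \cite{OA}]\label{thin}
There is an absolute integer $C_0$ such that every $k$-edge-connected multigraph has a spanning
tree containing at most a $C_0/k$ fraction of the edges of every cut.
\end{theo}

\begin{theo}[Haxell \cite{Hax}]\label{haxell}
Suppose that each of finitely many players has a family of sets of size at most $t$. Suppose that
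for every nonempty set $P$ of players and every set $Z$ with $|Z|\le(2t-1)(|P|-1)$, some player in
$P$ has a set disjoint from $Z$. Then the players can choose pairwise disjoint sets.
\end{theo}

Put $K=16C_0$. A {\em trail system} consists of edge-disjoint spanning closed trails
$W_{\beta,\gamma}$, one for each type $\beta$ and each $\gamma\in[K]$. Give each trail a direction
and number its visits to each vertex. A {\em station at $v$} is a tuple $(v,i,\gamma,j)$ such that
$W_{\beta,\gamma}$ visits $v$ at least $j$ times for some $\beta\in\cS_i$. These types $\beta$ are
{\em open} at the station, and the $j$-th visits of their trails to $v$ {\em belong} to it. The
{\em body} of the station is $T$ with the open branches removed, rooted at $z_i$.

\begin{lemma}\label{trails}
If $k\ge m\ell$, then every $k$-edge-connected graph has a trail system in which each trail visits
each vertex $v$ only $O(d(v)/k)$ times. Hence it uses $O(md(v)/k)$ edges at $v$ and has
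$O(\ell d(v)/k)$ stations at $v$.
\end{lemma}
\begin{proof}
Remove $2Km$ spanning trees one at a time by Theorem \ref{thin}. While half of every cut remains,
each tree takes at most a $2C_0/k$ fraction of each original cut. So half of every cut does remain
throughout. Of two edge-disjoint spanning trees, the second contains a subgraph with the same
odd-degree vertices as the first. Adding this subgraph to the first tree gives a spanning closed
trail.
\end{proof}

The next lemma is used to correct divisibility.

\begin{lemma}\label{residues}
For each type $\beta$, let $w_\beta\in\{|\beta|,2|\beta|-1\}$, and let $J_\beta$ be a directed
multigraph on a set $Y$ which is the arc-disjoint union of $K$ spanning closed directed walks. Let
$b:Y\to\mathbb Z$ have sum divisible by $m$. Then there are flows $f_\beta$ on $J_\beta$, with
values in $\{0,1\}$, such that $\sum_\beta w_\beta\dv f_\beta\equiv b\pmod m$.
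\end{lemma}
\begin{proof}
Put $W_i=\sum_{\beta\in\cS_i}w_\beta$. Then $W_0=1$, $W_i\le8W_{i-1}$, and $8W_i\ge m$ for the
largest $i$. Let $H_i$ consist of $w_\beta$ copies of $J_\beta$ for each $\beta\in\cS_i$. It is
$KW_i$-edge-connected, and half of the arcs of every cut go in each direction. Let $U_i$ be a
spanning tree of $H_i$ given by Theorem \ref{thin}. Call an integer function {\em $i$-small} if it
is the divergence of a real flow on $U_i$ whose values have absolute value at most $8W_i$.

Change $b$ by a multiple of $m$ at one vertex so that its sum is zero. Route it on the last tree
$U_i$ and reduce the flow values modulo $m$. This shows that $b$ is congruent to an $i$-small
function. We prove by induction that every $i$-small function $b'$ equals
$\sum w_\beta\dv f_\beta$ for some $0$--$1$ flows, the sum being over $\cS_0\cup\dots\cup\cS_i$.

If the cut of $H_i$ defined by $X\subset Y$ has $c$ arcs, then
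$|\sum_{v\in X}b'(v)|\le8W_i\cdot C_0c/(KW_i)=c/2$. So $b'$ is the divergence of a $0$--$1$ flow on
$H_i$. This settles $i=0$. For $i>0$, averaging over copies gives
$b'=\sum_{\beta\in\cS_i}w_\beta\dv g_\beta$, where $g_\beta$ has values in $[0,1]$. Extend
$g_\beta$ by a flow on $U_{i-1}$ to a circulation. Round this to an integral circulation, changing
each value by less than $1$, and let $f_\beta$ be its part on $J_\beta$. Then
$\dv g_\beta-\dv f_\beta$ is the divergence of a flow on $U_{i-1}$ bounded by $1$. Since
$W_i\le8W_{i-1}$, the function $b'-\sum_{\beta\in\cS_i}w_\beta\dv f_\beta$ is $(i-1)$-small.
\end{proof}

We also need to embed many trees with prescribed roots. Fix edge-disjoint subgraphs of a graph,
called {\em hosts}. A {\em job} is a rooted tree with at most $m$ edges, together with a host, a
vertex of that host as the image of the root, and at most $10m$ {\em forbidden} vertices. Its
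{\em size} is its number of edges. Some pairs of jobs are declared {\em rivals}, in such a way that
the rivals of any job have at most $10m$ vertices in total.

\begin{lemma}\label{jobs}
Suppose that every host $H$ has $\delta(H)\ge m\ell^2$, and that its jobs rooted at any vertex $v$
have total size at most $d_H(v)/\ell^2$. Then the jobs can be embedded edge-disjointly in their
hosts, using at most half of the edges at each vertex of each host. Moreover, the non-root vertices
of each job avoid its forbidden vertices and all vertices of its rivals.
\end{lemma}
\begin{proof}
In each host put $\rho(v)=\lceil d(v)/(m\ell^2)\rceil$. Let $w<2m$ be a power of two, and consider
the jobs with size in $(w/2,w]$. Those at $v$ can be split into $\rho(v)$ groups of $O(m/w)$ jobs,
and each has $O(m/w)$ rivals of such size. Greedy colouring therefore divides them into $O(m/w)$
{\em rounds}, each with no two rivals and with at most $\rho(v)$ jobs at any vertex $v$ of a host.
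We embed the rounds one after another, using at most $100w\rho(v)$ edges at $v$ per round. Over all
$w$ this is $O(m\ell\rho(v))\le d(v)/10$ edges.

Consider one round in one host. Give each vertex $v$ its own $100w\rho(v)$ tickets. An option for a
job is an embedding in unused edges, together with one ticket of $v$ for each of its edges at $v$.
Its non-root vertices must avoid the forbidden vertices and the vertices of rivals placed so far,
including their roots. So an option is a set of at most $3w$ edges and tickets. We check the
condition of Theorem \ref{haxell} for a set $P$ of jobs and a set $Z$ with $|Z|\le6w|P|$.

Let $Y_0$ be the set of vertices with at least half of their tickets in $Z$. Extending $\rho$ and
$d$ additively to sets, we have $\rho(Y_0)\le0.12|P|$. Starting from $Y=Y_0$, repeatedly add to $Y$
a vertex $v$ having fewer than $d(v)/10$ unused edges that are not in $Z$ and lead outside $Y$. When
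$v$ is added, at least $0.8d(v)$ of its edges are in $Z$ or lead to earlier members of $Y$. At the
end, therefore, $0.8d(Y\setminus Y_0)\le2|Z|+d(Y)/2$. This gives $d(Y)\le7|Z|+3d(Y_0)$ and
$$\rho(Y)\le\frac{2d(Y)}{m\ell^2}\le\frac{84w|P|}{m\ell^2}+0.72|P|<|P| .$$
So some job of $P$ has its root outside $Y$. It has only $O(m)$ vertices to avoid, and can be
embedded greedily outside $Y$ with edges and tickets not in $Z$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{large}.}
Set aside $\lambda$ edge-disjoint spanning trees, and delete copies of $T$ from the other edges for
as long as possible. A graph with no copy of $T$ has no subgraph of minimum degree $m$. So the
remaining graph $G$ is $\lambda$-edge-connected, and any $n$ of its vertices span at most
$2\lambda n$ edges. It suffices to decompose $G$.

A {\em partial copy} is an embedding of a subtree of $T$. The missing part of $T$ attached at an
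embedded vertex is said to be {\em pending} at the image of that vertex.

\step{Step 1: Trails and absorbers.}
Take a trail system from Lemma \ref{trails} with $k=\lambda$. For every station at a vertex $v$,
create jobs rooted at $v$: its body, and the stub of each open type. Thus each visit has its own
stub. The {\em envelope} of a station consists of its body and of the stubs at the visits
immediately before and after those that belong to it. The roots in an envelope are distinct, since
$G$ is simple and the trails are edge-disjoint. Declare jobs in a common envelope to be rivals. An
envelope has at most $2m+1$ vertices, and each job lies in at most two envelopes.

The jobs at $v$ have total size $O(m\ell d(v)/\lambda)$. So Lemma \ref{jobs} embeds them outside the
trails, with the members of each envelope vertex-disjoint. The unused edges form a spanning graph of
minimum degree at least $\lambda/4$. Choose in it a maximal family of edge-disjoint absorbers, and
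let $G'$ be what remains. By Lemma \ref{absorber} the family is nonempty. By the same lemma, the
vertices can be ordered so that each has at most $2m\ell^{250}$ earlier neighbours in $G'$.

Call a vertex {\em rich} if it lies in an absorber, and {\em poor} otherwise. Every absorber has at
least $2\lambda$ edges, so by Hall's theorem we can choose distinct {\em representatives}
$z_Q\in V(Q)$. Give each rich vertex a {\em home}, an absorber containing it, with $Q$ as the home
of $z_Q$. The stations $(z_Q,i,\gamma,1)$ and their visits are called {\em terminal}. Erase the
embeddings of their bodies and stubs.

\step{Step 2: Spare copies at poor vertices.}
For each poor vertex $v$, each $i$ and each $g\in[3]$, we construct in $G'$ a set of $2\mu$ partial
copies with $z_i$ at $v$. We call them {\em spare $(g,i)$-copies}. They will be edge-disjoint, and
all their pending parts will be at rich vertices. For these copies, branches are taken with respect
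to the root $z_i$.

Colour the vertices with tuples $(g,i,\pi,w)$, where $\pi\in\{S_i,T-S_i\}$ and $w<2e(\pi)$ is a
power of two. We call $g$ the {\em group} of the vertex. There are $O(\ell^2)$ colours. Each poor
vertex has at least $\lambda/5$ later neighbours in $G'$; fix $\lceil\lambda/5\rceil$ of them. Each
of these sets meets at most $m^3$ others. So Chernoff's bound and the local lemma give a colouring
in which every poor vertex has at least $\lambda/\ell^3$ later neighbours of every colour.

For a colour $(g,i,\pi,w)$ put $\nu=\lceil e(\pi)/w\rceil$. Select edges of $G'$ from poor vertices
to later vertices of this colour, so that each poor vertex is the earlier end of at least $10\mu\nu$
of them, and each vertex is the later end of at most $\nu$. The constant weight
$\nu/(2m\ell^{250})$ satisfies these bounds, so an integral selection exists.

Process the poor vertices in order. When $v$ is reached, consider every spare $(g,i)$-copy having a
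vertex at $v$, and every branch at that vertex. Suppose that the branch lies in $\pi$ and has size
in $(w/2,w]$. Embed its first edge as an unused selected edge from $v$ to a later vertex of colour
$(g,i,\pi,w)$ which is not yet in the copy.

This is always possible. Since $\nu w\le3e(\pi)$ for every colour, the branches to be handled at $v$
for given $g,i,\pi$ have total size at most $(2\mu+3)e(\pi)$. So at most $(4\mu+6)\nu$ of them ask
for the given colour. The vertices of one copy that have this colour and are later than $v$ are
roots of stubs of edge-disjoint branches in $\pi$, each of size more than $w/2$. There are at most
$2\nu$ of these. Hence fewer than $10\mu\nu$ edges are excluded.

Note that all embedded non-root vertices of a spare $(g,i)$-copy are in group $g$.

\step{Step 3: Covering the other edges.}
Let $R$ consist of the edges that are not in an absorber, a trail, an embedded job or a spare copy.
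Delete copies of $T$ from $R$ while possible. Then $R$ has an orientation with outdegrees at most
$m$. We perform rounds $i$, going down to $1$ from the least $i$ with $\mu2^i\ge m$. At the start
of round $i$, the graph $R$ is oriented with outdegrees at most $D=\mu2^i$.

Suppose that $R$ has a subgraph $H$ of minimum degree greater than $D/4$. A third of the edges of
$H$ avoid some one group $g$. For some partition $V(H)=A\cup B$, a quarter of these are directed
from $A$ to $B$. This gives at least $D|V(H)|/96$ edges, so Lemma \ref{balanced} applies. Remove the
resulting copies of $S_i$, which we call {\em pieces}, and repeat. Each piece avoids a group and
uses up $e(S_i)$ of the outdegree of its root. So each vertex is the root of at most
$D/e(S_i)\le2\mu$ pieces in the round.

A piece with a rich root becomes a partial copy, with $T-S_i$ pending there. If a piece has a poor
root and avoids group $g$, it replaces the $S_i$-part of a fresh spare $(g,i)$-copy at that root. The
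result is again a partial copy. The embedded edges of the replaced part are released, and they are
added to $R$ at the end of the round, directed from their later ends. They contribute at most
$2^i\le D/4$ to each outdegree. The old edges that remain can be reoriented with outdegrees at most
$D/4$. So the next round can begin.

After round $1$ the outdegrees are at most $\mu$. Go through all vertices in order, and treat each
edge directed out of the current vertex as a piece $S_0$ rooted there. Such an edge avoids a group.
Any edge released is directed out of a later vertex, and each vertex receives at most one such edge.
So the $2\mu$ spare copies suffice, and $R$ becomes empty.

\step{Step 4: Divisibility.}
Cut each trail into segments at its terminal visits, and direct each segment in either way. Every
non-terminal visit then has one entering and one leaving edge. We use each edge of
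$W_{\beta,\gamma}$ as the first edge of $\beta$, joining the body at its tail to the stub at its
head. For a terminal station we take two new bodies, of which only the root is embedded. One serves
the edges leaving in the original direction of their trails, and the other serves the edges leaving
in the opposite direction. Each of them is $T$ without the branches that it serves. Each edge
entering a terminal visit gets a new stub, pending there. By the disjointness within envelopes, all
the resulting trees are partial copies.

Now the edges outside the absorbers are partitioned into copies and partial copies, whose pending
parts are all at rich vertices. Let $p(Q)$ be the total size of the parts pending at vertices with
home $Q$. Since $m$ divides $e(G)$, it divides $\sum_Q(e(Q)-p(Q))$.

Reversing a segment of $W_{\beta,\gamma}$ from $z_Q$ to $z_{Q'}$ adds one pending branch $\beta$ and
one pending stub at $z_Q$, and removes one of each at $z_{Q'}$. So it moves $2|\beta|-1$ from
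$p(Q')$ to $p(Q)$. Apply Lemma \ref{residues} on the set of representatives, with the segments as
arcs and $w_\beta=2|\beta|-1$. We obtain directions for which $p(Q)\equiv e(Q)\pmod m$ for every $Q$.

\step{Step 5: Absorption.}
Make each pending part a job in the host $Q^0$, where $Q$ is the home of its root. Forbid the
embedded vertices of its partial copy, and let the other pending parts of that copy be its rivals.
The total size pending at a vertex is at most $3m$ from Step 2, $O(\mu\ell m)$ from Step 3 and
$O(\ell m)$ from Step 4. This is $O(m\ell^{34})$, so Lemma \ref{jobs} completes all the partial
copies. It removes exactly $p(Q)$ edges from each $Q^0$, and the rest of each $Q$ then has a
$T$-decomposition. \qed

\medskip\noindent{\bf Proof of Corollary \ref{family}.}
We use the concatenation device of \cite{Yu2}. Let $k\ge20h$ be an edge-connectivity that suffices
in Theorem \ref{main} for all trees with at most $20h$ edges. Let $G$ be $4k$-edge-connected, with
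$n$ vertices. Given the $\alpha_i$, put $N=\lfloor e(G)/(10h)\rfloor$ and write
$\alpha_i=t_iN+r_i$ with $0\le r_i<N$. Set aside $k$ edge-disjoint spanning trees, which have at
most $e(G)/2$ edges. From the other edges remove $r_i$ copies of each $H_i$ greedily. This is
possible because these copies have at most $e(G)/10$ edges, so at least $0.4e(G)\ge hn$ edges are
always available. Glue $t_i$ copies of each $H_i$ at a common vertex to form a tree $T$. The
remaining graph is $k$-edge-connected and has $Ne(T)$ edges, and $1\le e(T)\le20h$. A
$T$-decomposition of it completes the required partition. \qed

\section{Concluding remarks}
\begin{itemize}
\item
The exponent $300$ was chosen for convenience. The method loses logarithmic factors in several
places, and we do not obtain a linear bound. We conjecture that $k(T)=O(m)$.
\item
Theorem \ref{thin} enters only through Lemmas \ref{trails} and \ref{residues}. In the latter it
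allows the rounding error made with one large branch to be shared among many small ones.
\item
The bound in Corollary \ref{family} depends on the total size of $F$. It would be interesting to
replace this by the size of its largest member. Our trails need many copies of the same tree, so
they do not treat a list of pairwise non-isomorphic trees efficiently.
\end{itemize}

\appendix
\section{Proofs of Lemmas \ref{absorber} and \ref{balanced}}
We work in bipartite graphs whose two sides consist of {\em ports} and {\em hubs}. As in
\cite{Th2,Me}, we prescribe degrees exactly on one side and require only divisibility on the other.
In addition, different vertices of the tree will use disjoint sets of hubs, and hubs will have much
larger degrees than ports. Lemmas \ref{round} and \ref{network} show that this yields isomorphic
copies directly. Lemmas \ref{frame} and \ref{links} find a suitable subgraph. We use three more
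known results.

\begin{theo}[\cite{LTWZ}]\label{modk}
A $3k$-edge-connected multigraph has an orientation with any prescribed outdegrees modulo $k$,
provided that their sum is congruent to the number of edges.
\end{theo}

\begin{theo}[matrix Bernstein inequality \cite{Tr}]\label{bern}
Let $E$ be a sum of independent symmetric $n\times n$ random matrices $E_j$ with mean zero and norm
at most $1$, and let $\|\sum\mathbb EE_j^2\|\le V$. Then
$\Pr[\|E\|\ge t]\le2n\exp(-t^2/(2V+2t/3))$.
\end{theo}

\begin{theo}[Aharoni and Berger \cite{AB}]\label{ab}
Consider multigraphs with disjoint edge sets, all of whose components are $4\Delta$-edge-connected,
where $\Delta$ is a positive integer. Suppose that a symmetric conflict relation on all their edges
has maximum degree at most $\Delta$. Then one can choose a spanning tree in every component so that
no two chosen edges conflict.
\end{theo}

This is a special case of the matroid theorem of \cite{AB}. That theorem gives a base lying in a
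simplicial complex whenever $\eta(X)\ge\operatorname{rk}(E)-\operatorname{rk}(E\setminus X)$ for all
subsets $X$ of the ground set $E$. Here $\eta(X)$ is the topological connectivity of the complex
induced on $X$, plus two. Our graphic matroid has $2\Delta$ disjoint bases, so the right side is at
most $|X|/(2\Delta)$. For the complex of conflict-free sets, $\eta(X)$ is at least half the total
domination number of the conflict graph on $X$ \cite{Mes}, and hence at least $|X|/(2\Delta)$.

\medskip
The first lemma combines iterated rounding \cite{BF} with an eigenvalue argument in the style of
\cite{LRR}.

\begin{lemma}\label{round}
In a bipartite graph between tokens and hubs, let every token have degree $k$, and let every hub $b$
have degree $ky_b$, where $y_b\ge20$ is an integer. At each hub $b$, let at most $e^{y_b/100}$ sets
of incident edges be given, each of size at most $ky_b/100$. Then some subgraph has degree $1$ at
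every token, has degree $y_b$ at every hub $b$, and contains at most $y_b/2$ edges of each set given
at $b$.
\end{lemma}
\begin{proof}
Consider edge weights $x\in[0,1]^E$ with the required vertex sums. Put $g(t)=(2t-t^2)/10$ and
$$\Phi_b(x)=\sum_U\omega_U,\qquad\omega_U=\exp\Big(\sum_{e\in U}g(x_e)\Big),$$
where $U$ runs over the sets given at $b$. Initially $x_e=1/k$ and all hubs are {\em active}. We
maintain $\Phi_b\le e^{y_b/50}$ at active hubs, which holds initially, and we never change an
integral coordinate.

While there is an active hub, maximize $\sum x_e^2$ subject to these conditions. Let $n_b$ be the
number of fractional edges at $b$. We claim that some active hub has $n_b\le6$. Suppose not, and
consider directions $u$ supported on the fractional edges. The second derivative of $\Phi_b$ along
$u$ is
$$\sum_U\omega_U\Big(\sum_{e\in U}g'(x_e)u_e\Big)^2-\frac15\sum_e\sigma_eu_e^2,
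\qquad\text{where }\sigma_e=\sum_{U\ni e}\omega_U .$$
In the coordinates $\sqrt{\sigma_e}\,u_e$ with $\sigma_e>0$, the first form is positive semidefinite
with diagonal entries at most $1/25$. So at most $n_b/5$ of its eigenvalues are at least $1/5$. At
each active hub, require orthogonality to the corresponding eigenvectors and to the gradient of
$\Phi_b$. Require also that $u$ preserves all vertex sums.

An active hub imposes at most $2+n_b/5<n_b/2$ linear conditions. Any other vertex with a fractional
edge has at least two such edges, and imposes one condition. So there are fewer conditions than
fractional edges, and some $u\ne0$ satisfies them. Along $u$, each active $\Phi_b$ is constant or has
a strict local maximum at $x$. Thus $x\pm\varepsilon u$ are both feasible for small $\varepsilon$,
contradicting maximality.

Deactivate a hub with $n_b\le6$. Since $g(1)=1/10$, each of its sets has at most $y_b/5$ edges of
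weight $1$. It will therefore never have more than $y_b/5+6\le y_b/2$. When no hub is active, round
the remaining weights by the integrality theorem.
\end{proof}

Let $S$ be a rooted tree with $1\le e(S)\le m$. Call its vertices {\em even} or {\em odd} according
to their depth, and let $k_t$ be the degree of $t$. Choose some even non-root vertices, none below
another, call them {\em loose ends}, and delete everything below them. An embedding of the resulting
tree which maps even vertices to ports is a {\em seed}. Suppose that we are given edge-disjoint seeds
and a nonnegative integer $x(a)$ for each port $a$. For odd $t$, define the {\em demand} $x_t(a)$ as
$x(a)$ plus the number of seeds having a loose end that lies above $t$ and is mapped to $a$.

\begin{lemma}\label{network}
Let all ports have degree at most $\Delta$, where $\Delta\ge e(S)$. For each odd $t$, let $H_t$ be a
subgraph such that
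\begin{enumerate}
\item every port $a$ has degree $k_tx_t(a)$ in $H_t$;
\item every hub of $H_t$ has degree divisible by $k_t$ and at least $\ell^2\Delta$ in $H_t$;
\item no hub of $H_t$ lies in a seed or in another $H_{t'}$.
\end{enumerate}
Then the union of the seeds and the graphs $H_t$ decomposes into copies of $S$: one extending each
seed, and $x(a)$ others rooted at each port $a$.
\end{lemma}
\begin{proof}
Start with the seeds and with $x(a)$ bare roots at each port $a$. Treat the odd vertices $t$ in order
of depth, using $H_t$ to embed $t$ and its children in all partial copies that lack $t$. Call these
partial copies tokens, and put $k=k_t$. Inductively, exactly $x_t(a)$ tokens have the parent of $t$
at $a$. Divide the edges of $H_t$ at $a$ among them, $k$ to each.

Let a hub $b$ have degree $ky_b$ in $H_t$, so that $y_b\ge\ell^2$. Its edges belong to distinct
tokens. For each neighbour $a$ of $b$, consider the set of edges at $b$ whose tokens contain $a$. A
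port lies in at most $\Delta+x(a)\le2\Delta$ partial copies, so this set has size at most $ky_b/100$.
There are at most $my_b\le e^{y_b/100}$ such sets. Lemma \ref{round} now sends each token along one
of its edges to a hub, where we place $t$. By condition 3 this hub is new to the token. Each hub $b$
receives $y_b$ tokens, and none of its neighbours lies in more than half of them.

Next, give $k-1$ of the remaining edges at $b$ to each of these tokens, leading to ports that the
token does not contain. If $k>1$, take $k-1$ clones of each token. Every edge is allowed for at least
half of the clones. Every clone is allowed all but at most $\Delta\le(k-1)y_b/2$ of the edges. So
Hall's theorem gives the assignment.

The edges just assigned form a bipartite graph between tokens, of degree $k-1$, and ports $a$, of
degree $(k-1)x_t(a)$. Split each port into vertices of degree $k-1$. By K\"onig's theorem, colour the
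edges properly with the $k-1$ children of $t$. This embeds the children in every token and places
each child at $a$ exactly $x_t(a)$ times. Together with the seeds in which that child is a loose end,
these are the numbers needed for the induction.
\end{proof}

Let $D$ be a sufficiently large integer and let $L\ge(\log D)^5$ be an integer. Let $\cI$ be a family
of at most $D/L^2$ nonempty subsets of $[M]$ which contains $[M]$ and all singletons. A {\em frame}
is a connected bipartite graph whose hubs are partitioned into nonempty {\em classes}
$B_1,\ldots,B_M$, with the following properties. Here $B_I=\bigcup_{i\in I}B_i$.
\begin{itemize}
\item[(F1)] Every port has between $L$ and $10^4L$ neighbours in every class.
\item[(F2)] For every $I\in\cI$ and every partition of $B_I$ into two sets, the number of ports with
neighbours in both sets is either zero or at least $D/L^2$.
\end{itemize}

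\begin{lemma}\label{frame}
Suppose that a nonempty bipartite graph with sides $A,B$ has at least $D(|A|+|B|)/100$ edges, and
that all degrees in $A$ are at most $D$. Then it contains a frame with ports in $A$.
\end{lemma}
\begin{proof}
{\bf Case 1: at least half of the edges meet hubs of degree greater than $D^5$.}
Keep only these hubs, of which there are at most $|A|/D^4$. At least $|A|/400$ ports still have
degree at least $D/400$. Assign the hubs to the classes uniformly at random. By Chernoff's bound, for
some assignment at least $|A|/800$ ports have at least $L$ neighbours in every class. Keep these
ports, each with exactly $L$ edges to every class.

While (F2) fails, delete the ports counted in a violation. Each such step splits $B_I$ into more
components, for the relevant $I$. So at most $(D/L^2)\,|\cI|\,|A|/D^4<|A|/800$ ports are deleted. Any
component containing a surviving port is a frame.

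\step{Case 2: at least half of the edges meet hubs of degree at most $D^5$.}
Keep only these hubs. We pass to an expanding subgraph, in the manner of \cite{KS}. Then we choose
classes at random, which takes care of small sets, and finally we repair the cuts between large sets.

Put $N=D^{100}$, $J=\lceil\log N\rceil+1$, and $h(n)=J^{-1}\sum_{j=0}^{J-1}\min(n,2^j)$. Then
$0\le h(n)-h(n-1)\le1$. By considering the largest $2^j\le\min(x,y,N)$, we get
\begin{equation}\label{concave}
h(x)+h(y)-h(x+y)\ge\min(x,y,N)/(2J).
\end{equation}
Pass to a nonempty induced subgraph maximizing $\rho=e/(2n-h(n))$, where $e$ and $n$ are its size and
order, and call its sides $A,B$ again. Then $\rho\ge D/400$. By maximality all degrees are at least
$\rho$, and a cut with sides of sizes $x,y$ has at least $\rho\min(x,y,N)/(2J)$ edges.

Let $\Gamma(b)$ be the neighbourhood of $b$. For $Y\subseteq A$ and $C\subseteq B$ put
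$$\langle Y\rangle=\min(|Y|,|A\setminus Y|),\qquad
c_C(Y)=\sum_{b\in C}\frac{|\Gamma(b)\cap Y|\,|\Gamma(b)\setminus Y|}{d(b)} .$$
Placing each hub on the side that contains most of its neighbours shows that
\begin{equation}\label{expand}
c_B(Y)\ge\frac{\rho}{4J}\min(\langle Y\rangle,N).
\end{equation}

Independently for each hub, put it into at most one of $B_0,B_1,\ldots,B_M$, choosing each with
probability $p=2000L/D$. Let $P_b$ be the orthogonal projection of $\mathbb R^A$ onto the vectors
that are supported on $\Gamma(b)$ and have sum zero. Then
$c_C(Y)=\sum_{b\in C}\mathbf 1_Y^{\sf T}P_b\mathbf 1_Y$ and $\|\sum_bP_b\|\le D$. Put
$E_i=\sum_b(\mathbf 1[b\in B_i]-p)P_b$ and $t=L/(8J)$.

For each $i$ and each port $a$, consider the submatrix of $E_i$ on the ports within distance $2J$ of
$a$. Its dimension is $\exp(O(\log^2D))$. By Theorem \ref{bern} with $V=pD$, its norm exceeds $t$
with probability $\exp(-\Omega(\log^3D))$. Each such event is independent of all but
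$\exp(O(\log^2D))$ others, so by the local lemma we may assume that none occurs. Since $p\rho\ge5L$,
the diagonal entries show that every port has between $3L$ and $3000L$ neighbours in each $B_i$.

Moreover, the diagonal entry of $E_i^{2J}$ at $a$ depends only on the submatrix at $a$, so it is at
most $t^{2J}$. As $E_i^{2J}$ is positive semidefinite, the same bound holds for all its entries. Let
$u=\mathbf 1_Y/\sqrt{|Y|}$, where $1\le|Y|\le N$. Then
$(u^{\sf T}E_iu)^{2J}\le u^{\sf T}E_i^{2J}u\le Nt^{2J}$, so $|u^{\sf T}E_iu|\le2t$. With
\eqref{expand} this gives
\begin{equation}\label{small}
c_{B_i}(Y)\ge(L/J)\langle Y\rangle\ge2\langle Y\rangle\qquad\text{whenever }\langle Y\rangle\le N .
\end{equation}

\noindent{\bf Claim.} {\em Let $n\in\{D^{70},D^{100}\}$ and $q\le D$. Let $C_1,\ldots,C_q,R$ be sets
of hubs. Suppose that $c_{C_i}(Y)\ge\langle Y\rangle$ whenever $\langle Y\rangle\le n$, and that
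$c_R(Y)\ge n$ whenever $\langle Y\rangle\ge n$. Then there are disjoint sets $X_i\subseteq R$ such
that no port has two neighbours in $\bigcup X_i$, and
$c_{C_i\cup X_i}(Y)\ge\min(\langle Y\rangle,n/D^{30})$ for all $i$ and $Y$.}

\medskip\noindent{\bf Proof.}
We may assume that $|A|>2n$. Fix $i$. The function $c=c_{C_i}$ is the cut function of a weighted
graph on $A$. Its positive weights are at least $D^{-5}$, and its weighted degrees are at most $D$.
Choose a partition $\mathcal P$ of $A$ minimizing the weight between its parts minus
$\frac14\sum_{P\in\mathcal P}h(|P|)$. Call a part small if it has at most $n$ ports, and large
otherwise.

Let $U$ be a union of small parts. Merging them does not improve the partition, so the weight between
them is at most $|U|/4$. Since $c(P)\ge|P|$ for each of them, $c(U)\ge|U|/2$. Contract all parts, and
give each edge of weight $w$ the capacity $\lceil2w\rceil$. There is then an integral flow which
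sends one unit, for each port in a small part, to some large part. Move each such port to that large
part. This gives a partition $\mathcal P_i$ whose parts all have more than $n$ ports.

Suppose that $c(Y)<n/D^{30}$. Splitting a part $P\in\mathcal P$ does not improve the partition
either. So by \eqref{concave} the weight of the cut inside $P$ is at least
$\min(|P\cap Y|,|P\setminus Y|,N)/(8J)$. Hence $Y$ differs in at most $8Jc(Y)$ ports from a union
$Y'$ of parts of $\mathcal P$, and $c(Y')\le D^2c(Y)$. The cut of $Y'$ has capacity at most
$2D^7c(Y)$, which bounds the number of ports moved across it. We conclude that $Y$ differs in fewer
than $n/D^{22}$ ports from a union $Y''$ of parts of $\mathcal P_i$.

Form a multigraph on $\mathcal P_i$ with an edge for each path $aba'$, $b\in R$, whose ends lie in
different parts. It is $n$-edge-connected. Take $g=n/D^{18}$ copies of it, for each $i$. Say that two
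edges conflict if their hubs have a common neighbour, which includes the case of equal hubs. An edge
has at most $gq\cdot D^6\cdot D^{10}\le n/4$ conflicts. Theorem \ref{ab} gives a spanning tree in each
copy, with no conflicts. Let $X_i$ be the set of hubs used in the $g$ trees for $i$.

Suppose that $\langle Y\rangle>n$ and $c_{C_i}(Y)<n/D^{30}$. Then $\emptyset\ne Y''\ne A$, so each of
the $g$ trees has a path crossing $Y''$. These paths are vertex-disjoint, so at least $g/2$ of them
cross $Y$. Each of their hubs contributes at least $1/2$ to $c_{X_i}(Y)$. Thus
$c_{X_i}(Y)\ge g/4\ge n/D^{30}$, and the claim follows.

\medskip
Apply the claim with $n=N$, $q=1$, $C_1=B_0$ and $R=B$, obtaining a set $X$. Its hubs have disjoint
neighbourhoods, so $c_X(Y)\le\langle Y\rangle$. By \eqref{small} we may apply the claim again, with
$n=D^{70}$, $C_i=B_i\setminus X$ for $i\in[M]$, and $R=B_0\cup X$. We show that $A$ and the disjoint
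classes $B_i'=C_i\cup X_i$ induce a frame. Property (F1) is clear.

Split $B_i'$ into two nonempty sets. Let $\sigma$ ports have neighbours in both, and let $Y$ be the
set of ports with no neighbour in the second. If $\sigma<\rho/2$, then $\langle Y\rangle\ge\rho/2$, so
$\rho/2\le c_{B_i'}(Y)\le10^4L\sigma$. In either case $\sigma\ge D/L^2$. If a nontrivial partition of
a union of classes splits no class, then every port has neighbours on both sides, and $|A|\ge\rho$.
This proves (F2) and connectedness.
\end{proof}

In a frame, a {\em link} is a pair of edges $ab,ab'$ at a port $a$, called its {\em owner}. We view it
as an edge between $b$ and $b'$. Put $\Lambda=\lfloor D/L^5\rfloor$; in both applications
$\Lambda\ge1$. A {\em link system for $I$} is a set of edge-disjoint links forming a multigraph on
$B_I$ with two properties. Its components have the same sets of hubs as those of the subgraph of the
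frame induced by $B_I$ and the ports. Each of them is $\Lambda$-edge-connected. By (F1) no component
is a single hub, so every hub of $B_I$ lies in at least $\Lambda$ links.

\begin{lemma}\label{links}
Suppose that a list of members of $\cI$ covers each element of $[M]$ at most five times. Then a frame
has edge-disjoint link systems for the members of the list, which together use at most $12$ edges
between any port and any class.
\end{lemma}
\begin{proof}
By (F2), the multigraph of all links inside one class has $(D/L^2)$-edge-connected components. Take
$5\Lambda$ copies of it, and let links with the same owner conflict. Each link has at most
$5\Lambda\cdot10^8L^2\le D/(4L^2)$ conflicts. By Theorem \ref{ab} there are $5\Lambda$ maximal forests
in which each port owns at most one link in total. Give $\Lambda$ of them to each listed set
containing this class.

For each listed $I$, order its classes. At every port, add one link between each two consecutive
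classes, using new edges. Consider a partition of $B_I$ which splits a component of the corresponding
subgraph of the frame. If it splits a component within one class, then it is crossed by $\Lambda$
forest links. Otherwise each of the at least $D/L^2$ ports counted in (F2) owns an added link that
crosses it.
\end{proof}

We use link systems in the following way. Let $3k\le\Lambda$. Suppose that a subgraph with hubs in
$B_I$ is to consist of some fixed edges and of one edge from each link of a system for $I$. Its port
degrees do not depend on the choice. Then:
\begin{itemize}
\item[$(*)$] If all port degrees are divisible by $k$, the choice can be made so that all hub degrees
are divisible by $k$.
\end{itemize}
Indeed, all edges at a port go to one component of the link system. So each component receives a
multiple of $k$ edges, and Theorem \ref{modk} applies to it.

\medskip\noindent{\bf Proof of Lemma \ref{balanced}.}
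Put $L=\ell^6$ and $M=e(S_i)$. Partition $[M]$ into sets $I_t$ of size $k_t$, one for each odd vertex
$t$ of $S_i$, and include them in $\cI$. Take a frame, and two link systems for each $I_t$. Here
$\Lambda\ge\ell^3M$. Let $H_t$ contain both edges of each link in the first system, one edge of each
link in the second, and enough further edges to $B_{I_t}$ to give every port degree $12k_t$. By $(*)$
its hub degrees can be made divisible by $k_t$, and they are at least $\Lambda$. Apply Lemma
\ref{network} to the union of the $H_t$, with no seeds, $x(a)=12$ and $\Delta=12M$. \qed

\medskip\noindent{\bf Proof of Lemma \ref{absorber}.}
Put
$$s=\ell^{37},\qquad X=\ell^{40},\qquad L=\ell^{41},\qquad D=m\ell^{250},\qquad
\text{so that}\quad\Lambda=m\ell^{45}.$$
The given graph has a bipartite subgraph of minimum degree at least $D$. Keep exactly $D$ edges at
each vertex of its larger side. The result satisfies the hypothesis of Lemma \ref{frame}.

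\step{Roles and classes.}
We will apply Lemma \ref{network} to $T$ six times, and we call these applications {\em networks}
$1,\ldots,6$. In each, $T$ is rooted at $r$ or at the neighbour of $r$. This choice decides which side
of $T$ is odd, and it does not affect the branches in any $\cS_i$. Networks 3 and 4 use the two
different roots, and so do networks 5 and 6. In networks 1 and 2 the odd side is a largest side of
$T$. A {\em role} is a pair consisting of a network and an odd vertex in it. Its {\em degree} is the
degree of that vertex.

A largest side of $T$ has more than $m/2$ vertices, with degree sum $m$. So for some
$\kappa\in\{1,2\}$ it has at least $m/8$ vertices of degree $\kappa$. Let $m/16<2^{q-1}\le m/8$. In
each of networks 1 and 2, declare $2^{q-1}$ roles of degree $\kappa$ to be {\em soft}. Identify these
two sets of roles with the two sides of the $q$-dimensional cube. All other roles are {\em hard}.

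Each class will belong to two roles in different networks. For every edge of the cube, create a
{\em cube class} belonging to its two ends. For every hard role of degree $k$, create $k$ {\em hard
classes} belonging to it. Each hard class also belongs to a soft role in a different network, chosen
so that every soft role gets $O(1)$ hard classes. The total number of classes is
$M=q2^{q-1}+6m-\kappa2^q=\Theta(m\ell)$.

Include the set of classes of each role in $\cI$, and take a frame. By Lemma \ref{links}, choose two
link systems $R_\tau,O_\tau$ for every role $\tau$, and one for $[M]$. A port owns at most
$6M\le\Lambda/4$ links. So by Theorem \ref{ab} we can replace $O_\tau$, for every soft $\tau$, by a
maximal forest in it, in such a way that each port owns at most one link in all these forests. Call
these links {\em parity links}.

\step{The absorber.}
Let $P$ consist of the link system for $[M]$ and of $s$ further edges from each port to each class.
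It is $sM$-edge-connected, since a cut either separates two hubs or cuts off a set of ports. Its
ports have degree $O(sM)$. Put $Y=\lfloor\kappa X/q\rfloor-3s$. At each port choose further
{\em ordinary} edges: $X+s$ to each hard class and $2Y$ to each cube class. Let $Q$ consist of $P$, the
ordinary edges, and all the $R_\tau$ and $O_\tau$. Its ports have degree $O(mX)$.

Take a trail system in $P$ from Lemma \ref{trails}. Each trail visits each port $O(1)$ times. Divide
the other edges of $P$ between two hosts: $P_2$ takes those going to the classes of networks 5 and 6,
and $P_1$ takes the rest. Both have minimum degree at least $ms$. Create the following jobs.
\begin{itemize}
\item For each station at a hub $b$, take its body, rooted at $b$ in the host containing $b$. Forbid
the ports immediately before and after the visits that belong to the station.
\item For each parity link, take $T-S_0$, rooted at its owner in $P_1$. Forbid the two hubs of the
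link.
\end{itemize}
Their total size is $O(d_P(b)/s)$ at a hub $b$, and at most $m$ at a port. Embed them by Lemma
\ref{jobs}, and let $Q^0$ be the unused part of $P_1\cup P_2$. It spans $Q$ and has minimum degree at
least $ms/2$. Now let $F\subseteq E(Q^0)$ with $|F|\equiv e(Q)\pmod m$. We must decompose $Q-F$.

\step{Divisibility at the ports.}
Whenever a trail $W_{\beta,\gamma}$ passes through $a,b,a'$, with $b$ a hub, we choose one of $ba$ and
$ba'$. We attach it to the body of the station as the first edge of $\beta$. This turns each body into
a seed. A seed whose body lies in $P_1$ goes to network 5 or 6, and one whose body lies in $P_2$ goes
to network 3 or 4. In both cases we take the network in which $z_i$ is odd. Thus no seed meets a class
of its own network. Let $u_\beta(a)=O(1)$ be the number of edges chosen at $a$ for the type $\beta$.

One edge of each parity link will complete its copy of $T-S_0$ to a copy of $T$. Let $n(a)$ be the
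number of edges of $Q-F$ at $a$ that are in no embedded job, reduced by one if $a$ owns a parity link.
Counting the edges missing from the jobs gives
$$\sum_an(a)\equiv\sum_a\sum_\beta|\beta|\,u_\beta(a)\pmod m .$$
Let $J_\beta$ be the directed multigraph on the ports with an arc $aa'$ for each passage $a,b,a'$ of
the trails $W_{\beta,\gamma}$. Changing the choice from $ba'$ to $ba$ on a set of arcs adds the
divergence of that set to $u_\beta$. By Lemma \ref{residues} with $w_\beta=|\beta|$, we can therefore
arrange that
\begin{equation}\label{total}
n(a)=m\,(x(a)+5X)+\sum_\beta|\beta|\,u_\beta(a)
\end{equation}
for integers $x(a)$. The number of ordinary edges at $a$ is $6mX-3sq2^q+O(ms+M)$, and $a$ has at most
$(s+12)M$ other edges. Since $M\le q2^q$, it follows that $X-O(s\ell)\le x(a)\le X$.

Network 1 will have $x(a)$ new copies rooted at $a$, and each other network will have $X$. Together
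with the seeds, this determines a demand $x_\tau(a)$ for each role $\tau$. A vertex of $T$ lies in the
stubs of at most $\ell$ types, so
$$X-O(s\ell)\le x_\tau(a)\le X+O(\ell).$$
The odd vertices in the stub of $\beta$ have degree sum $|\beta|-1$. Hence \eqref{total} says that the
edges still to be distributed at $a$ number exactly $\sum_\tau k_\tau x_\tau(a)$, where $k_\tau$ is the
degree of $\tau$. It remains to divide them into graphs $H_\tau$ satisfying Lemma \ref{network}.

\step{Hard roles.}
For a hard role $\tau$, let $H_\tau$ contain all edges of $R_\tau$, one edge from each link of
$O_\tau$, and enough ordinary edges to give each port $a$ degree $k_\tau x_\tau(a)$. Take the ordinary
edges as evenly as possible from the $k_\tau$ classes of $\tau$. By $(*)$, we can make all hub degrees
divisible by $k_\tau$. Afterwards only $O(s\ell)$ edges remain between any port and any hard class.

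\step{Soft roles.}
Fix a port $a$. For each soft role $\tau$, assign the edges of $R_\tau$ at $a$ to $\tau$, and count a
link of $O_\tau$ owned by $a$ as one edge of $\tau$. Divide the ordinary edges to each cube class
equally between its two roles. Assign every other remaining edge to a soft role of its class. Each
soft role now has $qY+O(s\ell)$ edges at $a$. This differs from the required $\kappa x_\tau(a)$ by
$O(s\ell)$, and by \eqref{total} the differences add up to zero.

Every set of at most half of the vertices of the cube has at least as many boundary edges as vertices.
So the differences can be cancelled by an integral flow on the cube with values $O(s\ell)$. As
$Y=\Theta(\ell^{39})$ is larger than this, we can realize the flow by reassigning ordinary edges of
cube classes. Do this at every port.

If $\kappa=2$, each component of the forest $O_\tau$ now receives an even number of edges. Working
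inwards from its leaves, choose one edge of each link for $H_\tau$ so that all hub degrees are even. If
$\kappa=1$, choose arbitrarily. The other edge of each parity link completes its copy of $T-S_0$.

Each $H_\tau$ contains $R_\tau$, so its hub degrees are at least $\Lambda=m\ell^{45}$, while all port
degrees are $O(m\ell^{40})$. Different roles in the same network have disjoint sets of classes. Lemma
\ref{network} therefore applies to each of the six networks. Together with the copies completed by
parity links, they give a $T$-decomposition of $Q-F$. \qed

\end{document}
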